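# Pinching without expansion: the Bullett–Haïssinsky conjecture and matings with Hecke groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the pinching deformations of Bullett and Haïssinsky converge for every quadratic polynomial with connected Julia set and every rational slope, unless the pinched arcs form a loop. This proves their conjecture that each cusp representation of $C_2*C_3$ can be mated with every quadratic polynomial in the Mandelbrot set outside one limb. The convergence theorem holds in every degree for polynomials without irrationally indifferent cycles. For all such polynomials it proves the Bullett–Freiberger conjecture on matings with Hecke groups. No assumption is made on critical recurrence, renormalization, local connectivity or area.

## 1. Introduction

Given a polynomial $Q$ of degree $d+1$ and a Möbius involution $\iota$, let $F=\iota\circ\mathrm{Cov}_0^Q$ be the $d:d$ correspondence $z\mapsto w$ defined by
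$$\frac{Q(z)-Q(\iota w)}{z-\iota w}=0 .$$
Bullett and Penrose [BP] discovered matings between quadratic polynomials and the modular group among such correspondences, in the family
$$\Big(\frac{az+1}{z+1}\Big)^2+\Big(\frac{az+1}{z+1}\Big)\Big(\frac{aw-1}{w-1}\Big)+\Big(\frac{aw-1}{w-1}\Big)^2=3k. \tag{1}$$

Bullett and Harvey [BHv] mated every $z^2+c$, with $c$ in the Mandelbrot set $\mathcal M$, with every discrete faithful representation of $C_2*C_3$ having connected ordinary set. Pinching an arc of slope $p/q$ deforms such a group to a cusp group $r_{p/2q}$. The group $r_0$ is the modular group, and in general the limit set is a circle packing.

Bullett and Haïssinsky [BH] proposed to pinch the correspondence along with the group. Their Conjecture 2 states that the family (1) contains a mating of $r_{p/2q}$ with $z^2+c$ for every $c\in\mathcal M$ outside the limb $\mathcal M_{1-p/q}$.

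### Previous results

* Convergence of the pinching is proved in [BH] in two cases. The first is slope $0$, for weakly hyperbolic polynomials whose critical point is nonrecurrent or does not accumulate on the $\beta$-fixed point. The second is arbitrary slope, for $c=0$. I know of no later progress on Conjecture 2 for nonzero slopes. The analogous theorems for rational maps assume weak hyperbolicity [HT] or geometric finiteness [CT].

* Matings with the modular group (Conjecture 1 of [BH]) are now available by another route. Bullett and Lomonaco [BL] mate it with parabolic quadratic rational maps, and Petersen and Roesch [PR] relate those maps to quadratic polynomials. This route does not give convergence of the pinching.

* Bullett and Freiberger [BF] conjectured that every polynomial of degree $d$ with connected Julia set can be mated with the Hecke group $\mathcal H_{d+1}$. The version for parabolic rational maps is proved in [BLLM]. For polynomials, the best result is that of Luo, Lyubich and Mukherjee [LLM]. It covers geometrically finite polynomials, and finitely renormalizable polynomials with all cycles repelling. The difficulty caused by cusps for general polynomials is noted again in [LMM].

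### New results

The terms in the first theorem are defined in Section 2. Unpinched matings exist for every polynomial with connected Julia set, and they include those of Bullett and Harvey.

**Theorem A.** *Let $P$ be a polynomial with connected Julia set. Assume that $P$ is quadratic or has no irrationally indifferent cycle. The pinching deformation of slope $p/q$ of any unpinched mating of $P$ converges if and only if its $q$ principal arcs land at distinct points of the Julia set. This condition is automatic when $q=1$.*

**Theorem B.** *Conjecture 2 of [BH] is true. For every $0\le p/q<1$ and every $c\in\mathcal M\setminus\mathcal M_{1-p/q}$, the family (1) contains a mating of $z^2+c$ with $r_{p/2q}$. For $p/q=0$ no parameter is excluded, and one can take $k=1$.*

As in [BH, §3.2], a mating here is a holomorphic correspondence with two properties. It is topologically conjugate to the correspondence obtained from a Bullett–Harvey mating by collapsing the arcs. Also, the stabilizer of each principal component of its ordinary set acts conformally as $PSL_2(\mathbb Z)$ on $\mathbb H$.

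Let $\sigma,\rho$ be the standard generators of $\mathcal H_{d+1}$, of orders $2$ and $d+1$.

**Theorem C.** *The Bullett–Freiberger conjecture holds for every $P$ as in Theorem A. That is, with $d=\deg P$, there are a correspondence $F_1=\iota_1\circ\mathrm{Cov}_0^{Q_1}$ and a completely invariant partition $\hat{\mathbb C}=\Omega_1\sqcup(\Lambda_-\cup\Lambda_+)$ such that:*

1. *a conformal isomorphism $\Omega_1\to\mathbb H$ conjugates the branches of $F_1$ to $\sigma\rho^j$, $1\le j\le d$;*
2. *$\Lambda_-\cap\Lambda_+$ is one point, and both $F_1:\Lambda_-\to\Lambda_-$ and $F_1^{-1}:\Lambda_+\to\Lambda_+$ are conjugate to $P|K(P)$ by homeomorphisms conformal on the interior.*

The hypothesis on $P$ is used only to verify a condition at one cycle, which we call tameness. I do not know whether this condition always holds in degree at least $3$ when there are Siegel or Cremer cycles. That case of the Bullett–Freiberger conjecture is not settled here.

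### Method

Earlier proofs use expansion to transport annuli to every point and scale. We instead let $M(t)$ be the largest of finitely many capacities at time $t$ of the deformation, and prove $M(t)\le C+\frac12M(t)$.

The analytic tool is a covering inequality in the spirit of Schramm's transboundary extremal length [Sc]. Recurrent critical orbits are handled by a stopping-time argument, using an adaptation of Rivera-Letelier's construction of nice sets [Ri]. The passage from moduli to equicontinuity follows [HT]. Area estimates also play a central role in [CT].

**Conventions.** Diameters, distances and areas are spherical, and $B(S,r)$ is the $r$-neighbourhood of $S$. A *pullback of depth $k$* of a set $S$ is a component of $f^{-k}(S)$. Its *degree* is the degree of $f^k$ on it.

## 2. The correspondences and their arcs

### 2.1 Unpinched matings

Let $P$ have degree $d\ge2$ and connected Julia set. An *unpinched mating* of $P$ is a correspondence $F=\iota\circ\mathrm{Cov}_0^Q$ with a Jordan domain $V$ such that:

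* $\iota V=\hat{\mathbb C}\setminus\overline V$, and $Q$ is univalent near $\overline{\iota V}$;
* $Q^{-1}(Q(\iota V))=\iota V\sqcup V_1$, where $V_1\Subset V$ is a Jordan domain;
* the branch $f=\iota\circ(Q|\iota V)^{-1}\circ Q:V_1\to V$ of $F$ is hybrid equivalent to $P$.

The annulus $V\setminus\overline{V_1}$ then contains $\infty$ and one further critical point $c_*$ of $Q$, which is simple.

Such correspondences are given by the surgery of [BHv], extended to higher degree in [RL]. We recall it. Take a polynomial-like restriction $P:V_1\to V$ bounded by equipotentials. Glue two copies of $\overline V$ by a smooth orientation-reversing involution of $\partial V$, and let $\iota$ exchange them. Form a target sphere by attaching a disc $\Delta$ to $V$.

Put $Q=P$ on $V_1$ and $Q=\iota$ on $\iota V$. On the remaining annulus, interpolate by a quasiregular cover of $\Delta$ modelled on $z^d(z-1)$ over the complement of a small disc about $0$. Pull back the conformal structure of $\Delta$, spread it by $P$ and $\iota$, and straighten.

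Let $K$ be the filled Julia set of $f$. Put
$$\mathbf K=K\cup\iota K,\qquad J=\partial\mathbf K,\qquad \Omega=\hat{\mathbb C}\setminus\mathbf K,$$
and extend $f$ to $\iota V_1$ as $\iota f\iota$.

### 2.2 Arcs and lenses

On the boundary of the disc $\Delta=Q(\overline V\setminus V_1)$, identify $Q(z)$ with $Q(\iota z)$ for $z\in\partial V$. This folds $\partial\Delta$ onto a segment $e$ and produces a Riemann sphere $\Sigma$.

The map $Q$ on $\overline V\setminus V_1$ extends, by $\pi f=\pi\iota=\pi$, to a holomorphic branched covering $\pi:\Omega\to\Sigma$. Its fibres are generated by $\iota$ and the fibres of $Q$. They are the grand orbits of $F$, because $\iota$ is a branch of $FF^{-1}F$. We give $\Sigma$ a cone point of order $d+1$ at $\infty$, and cone points of order $2$ at $Q(c_*)$ and at the ends of $e$.

Join $Q(c_*)$ to $\infty$ by an arc $e'$ inside $\Delta$. The set $Q^{-1}(e')$ consists of a Jordan curve through $c_*$ and $\infty$, together with $d-1$ *slits* issuing from $\infty$. It cuts $V\setminus\overline{V_1}$ into an outer and an inner cylinder, with the slits on the inner side.

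The free ends of the slits, their $\iota$-images, and all their iterated $f$-preimages are called *tips*. Over each cone point, the local degree of $\pi$ equals the order of that point, except at the tips, where it is $1$.

Identify $\Sigma$ with $\mathbb R^2/(\mathbb Z^2,\pm1)$ by an orientation-preserving homeomorphism taking $e,e'$ to the vertical edges. Let $\delta$ be the segment of slope $p/q$ that joins two corners and avoids $\infty$. For $d=2$ this is the arc $\delta_{p/q}$ of [BH], up to isotopy.

A disc neighbourhood of $\delta$ containing no other cone point is conformally the quotient of a strip $\{\xi+iy:|y|<2\}$ by an infinite dihedral group. Lifting an isotopy of $\Sigma$ and moving $V$ accordingly, we may assume that $\delta$ is the image of $\{y=0\}$ and that the neighbourhood is thin in the flat picture.

The components of $\pi^{-1}(\delta)$ are the *arcs*. The components of $\pi^{-1}\{|y|\le1\}$ are the *lenses*. Each lens is parametrized by the strip $|y|\le1$, two-to-one if its arc ends at a tip and injectively otherwise. A *tail* of a lens is the image of a half-strip.

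The flat picture describes all arcs. They cross the circle $\partial V$, of length $1$, at $q$ equally spaced points. An arc entering $V$ runs through the two cylinders and enters $V_1$. The map $f$ sends this entry point to the point of $\partial V$ at clockwise distance $p/q$ from the start. Thus the arc runs inward forever.

An arc followed outward reaches $\partial V$, or ends at a tip, or crosses a slit or an iterated preimage of one and then runs inward. Consequently:

* There are $q$ *principal* arcs, running from $K$ to $\iota K$. The map $f$ permutes their ends at $K$ with rotation number $-p/q$.
* Every other arc is a pullback of one of the finitely many arcs meeting the slits, or of its $\iota$-image. The ends of these finitely many arcs are mapped by $f$ to principal ends.

Put $g=f^q$. A principal tail is invariant under a branch of $g^{-1}$, which acts on the strip by a real translation. After straightening $f$, the tail therefore stays at bounded hyperbolic distance from a periodic external ray. It converges to the landing point of that ray, which is a fixed point of $g$, either repelling or of multiplier $1$ [Mi1, §18].

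The $q$ landing points on $K$ are all distinct or all equal. Indeed, landing together is a translation-invariant equivalence relation on $\mathbb Z/q$ with unlinked classes, and the cosets of a proper nontrivial subgroup are linked. For $P=z^2+c$ and $q\ge2$, the points coincide exactly when $c\in\mathcal M_{1-p/q}$, with the root included [Mi2].

### 2.3 The deformation

For $0\le t<1$, give each lens the conformal structure of
$$d\xi^2+\frac{dy^2}{\max(|y|,1-t)^2},$$
and use the standard structure elsewhere. The resulting structure $\mu_t$ is invariant under $\iota$ and $\mathrm{Cov}_0^Q$, hence under $f$. The same formula defines $\mu_1$ on $\Omega^\circ=\Omega\setminus\pi^{-1}(\delta)$.

Two points belong to the same *class* if they are equal or are joined by a finite chain of closed arcs. Let $h_t$ straighten $\mu_t$ and fix three chosen points of $\Omega^\circ$, including $\infty$.

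The pinching *converges* if the following hold as $t\to1$:

* $h_t$ tends uniformly to a map $h$ whose fibres are exactly the classes;
* $h_tFh_t^{-1}$ tends to a correspondence $F_1=\iota_1\circ\mathrm{Cov}_0^{Q_1}$ with $\deg Q_1=d+1$.

If $q\ge2$ and the landing points coincide, two principal arcs form a Jordan curve, and their class separates the sphere. No fibre of a uniform limit of homeomorphisms of the sphere separates it. This proves the "only if" part of Theorem A.

**From now on the landing points are distinct.** Let $A$ be the set of the $2q$ endpoints of the principal arcs, and put
$$A'=f^{-1}(A)\setminus A,\qquad X=\bigcup_{k\ge0}f^{-k}(A').$$
For $x\in X$, let $\ell(x)$ be the unique time with $f^{\ell(x)}x\in A'$.

**Lemma 2.1.** *Every nontrivial class is a finite tree. There are finitely many* initial *classes: the closed principal arcs, and some trees in $V\cup\iota V$ meeting $J$ only in $A'$. Every other nontrivial class is a pullback of one of the latter trees, of degree at most $2^{d-1}$.*

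*Proof.* Every end is eventually mapped to a principal end, and $f$ is locally injective at $A$. So exactly one end lands at each point of $A$, and each closed principal arc $\overline\gamma$ is a class.

We have $Q(A)=Q(A\cap\iota K)$, and $Q$ is univalent near $\iota K$. Hence $Q(\overline\gamma)$ is an embedded arc in $\mathbb C$ that touches no different image of a closed arc. Since $Q$ is a polynomial, the components of $Q^{-1}(Q(\overline\gamma))$ are finite trees, and they are classes. These and their $\iota$-images are the initial classes. They contain all arcs meeting the slits, so the remaining classes are their pullbacks.

The successive images of such a pullback, up to the initial class, are disjoint trees. They contain at most $d-1$ critical points in total. On a tree with $m$ critical points, $f$ has degree $m+1\le2^m$. ∎

## 3. Orbits that land on the pinched cycle

Call $A$ *tame* if at least one of the following holds.

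**(a)** The $\omega$-limit sets of the critical points of $f$ avoid $A'$.

**(b)** Each point of $A$ has arbitrarily small neighbourhoods in $J$ whose relative boundary is a finite set of eventually periodic points.

**Lemma 3.1.** *If $P$ is as in Theorem A, then $A$ is tame.*

*Proof.* Suppose there is no irrationally indifferent cycle. Kiwi's theorem on the triviality of periodic fibres [Ki] says that a periodic point of the Julia set is separated, within the Julia set, from any other point by a finite set of eventually periodic points. The complement of such a finite set in the Julia set has finitely many components, since only finitely many rays land on it. Compactness gives (b).

Now suppose that $P$ is quadratic with an irrationally indifferent cycle of period $m$. For $m=1$, Dudko and Lyubich [DL, Theorem 1.2] prove that the critical point lies in a compact set $H$ on which $P:H\to H$ is a homeomorphism. For $m>1$, the polynomial has a quadratic-like renormalization of period $m$ with an irrationally indifferent fixed point [DH, Mi2]. Straightening it gives such a set $H$ for $P^m$.

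The closure of the critical orbit lies in $\bigcup_{j<m}P^j(H)$, and $P^m$ is a homeomorphism of each $P^j(H)$. These sets therefore contain no strictly preperiodic point. This gives (a). ∎

This is our only use of [DL]. **In the rest of the paper we assume only that $A$ is tame.**

Call $x\in X$ *$r$-regular* if the pullback of $B(f^{\ell(x)}x,r)$ to $x$ contains no critical point of $f^{\ell(x)}$ other than possibly $x$. This pullback then has degree at most $2^{d-1}$.

Given $\varepsilon>\eta>0$ and $D$, call a time $k<\ell(x)$ *good* for $x$ if $f^kx\in B(a',\eta)$ for some $a'\in A'$, and the pullback of $B(a',\varepsilon)$ to $x$ by $f^k$ has degree at most $D$.

**Proposition 3.2.** *For every sufficiently small $\varepsilon$ and every $\eta\in(0,\varepsilon)$ there is $D$ with the following property. For every $n$ there is $r>0$ such that each $x\in X$ is $r$-regular or has at least $n$ good times.*

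*Proof.* Under (a), the critical values of the iterates do not accumulate on $A'$. So every $x$ is $r$-regular for one fixed $r$. Assume (b).

**Step 1.** *There is $\varepsilon_0>0$ such that for every $\alpha>0$ there is $\alpha'\in(0,\alpha)$ with the following property. If a continuum $C\subset J$ meets $B(A',\alpha')$, and $f^k(C)\subset B(A',\varepsilon_0)$ for some $k\ge1$, then $C\subset B(A',\alpha)$.*

For each $a\in A$ fix a small relatively open neighbourhood $N\subset J$ as in (b). The local inverse iterates $g^{-m}$ are defined on $\overline N$, stay near $a$, and converge uniformly to $a$. In the parabolic case this holds because the repelling petals cover $J\setminus\{a\}$ near $a$.

The forward orbit of $\partial N$ is finite. Choose $\varepsilon_0$ so small that this orbit meets $B(A',\varepsilon_0)$ only in $A'$. Require also that the pullbacks of $B(A',\varepsilon_0)$ by $f^{\ell(z)}$ to the finitely many points $z\in\partial N\cap X$ stay away from $a$.

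Suppose $C$ leaves $B(A',\alpha)$. Then, for an $m$ depending only on $\alpha$, a subcontinuum $C_1$ of $f(C)$ lies in $g^{-m}\overline N$ and joins $g^{-m}\partial N$ to a point near $a$. The continuum $C_2=g^m(C_1)$ contains a point $z\in\partial N$. It comes arbitrarily close to $a$ if $\alpha'$ is small enough.

The first $qm$ images of $C_1$ stay near $A$. So $j=k-1-qm$ is positive, and $f^j(C_2)\subset B(A',\varepsilon_0)$. This forces $f^jz\in A'$. Thus $C_2$ lies in one of the pullbacks that stay away from $a$, a contradiction.

**Step 2: traps.** A closed neighbourhood in $J$ with finite boundary has finitely many components. So each $a'\in A'$ has arbitrarily small continuum neighbourhoods $C$ in $J$. Add to $C$ a closed disc about $a'$ whose intersection with $J$ lies in $C$, and fill the holes. The result is a full continuum neighbourhood of $a'$ in the sphere. Its intersection with $J$ is connected, since each component of $J$ in the closure of a hole reaches $C$.

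Let $G$ be the union of these neighbourhoods over $A'$. Take them so small that $G\subset B(A',\alpha')$, where $\alpha'$ corresponds to $\alpha=\varepsilon_0$. Require also that any critical orbit meeting $G$ has closure meeting $A'$. Such an orbit lies in $J$. We take $\varepsilon$ with $B(A',\varepsilon)\subset G$.

A *link* of depth $k$ is a set $G'\cap J$, where $G'$ is a pullback of $G$ of depth $k$. Links are connected. To see this, let $G_0\subset G$ be the set $G\cap J$ with its holes filled. It contains all critical values of $f^k$ in $G$. The degree of a pullback of a full continuum is one more than its number of critical points. Hence $G'$ contains exactly one pullback of $G_0$. That pullback is a full continuum with boundary $G'\cap J$.

A *chain* is a finite family of links with connected union. We claim that a chain containing a link of depth $0$ lies in $B(A',\varepsilon_0)$.

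Argue by induction on the number of links. Removing the links of depth $0$ leaves shorter chains, each meeting $G$. If one of them has minimal depth $k\ge1$, its image under $f^k$ is a chain with a link of depth $0$. By induction that image lies in $B(A',\varepsilon_0)$. By Step 1, so does the shorter chain. This proves the claim.

It follows that Step 1 applies to every chain of links of positive depth. For small $\beta>0$, take the union of $J\cap B(A',\beta)$ and all such chains meeting it. We call this union a *trap*. Traps are neighbourhoods of $A'$ in $J$, and they shrink to $A'$ as $\beta\to0$. By construction,
$$\text{a link of positive depth that meets a trap is contained in it.}\tag{2}$$

**Step 3: stopping times.** Fix a trap $T_0\subset B(A',\eta)$. Given further traps $T_1,T_2,\dots$ and a point $z\in J$, define times
$$s_1(z)<k_1(z)<s_2(z)<k_2(z)<\cdots$$
as follows, starting from $k_0=-1$. The time $s_j$ is the first visit to $T_j$ after $k_{j-1}$. The time $k_j$ is the first visit to $T_0$ after $s_j$. A time that does not exist is $\infty$.

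Let $\mathcal C$ be the set of critical points outside $X$ whose orbits meet $G$. These orbits accumulate on $A'$ without hitting it, so all their stopping times are finite. Choose $T_j$ inductively so that no $c\in\mathcal C$ visits $T_j$ at or before time $k_{j-1}(c)$.

Suppose $f^kx\in G$, and pull $G$ back along $x,fx,\dots,f^kx$. Suppose the pullback at a time $i<k$ contains a critical point $c$. If $c\in X$, then $k-i\le\ell(c)$. Otherwise $c\in\mathcal C$, and by (2) the points $f^lx$ and $f^{l-i}c$ lie in the same traps for $i\le l<k$. Since each stopping time is chosen as early as possible,
$$i+k_j(c)<k\quad\Longrightarrow\quad k_j(x)\le i+k_j(c).\tag{3}$$

Take $k=k_j(x)<\ell(x)$ and $c\in\mathcal C$. There are two cases.

* If $i>s_j(x)$, the orbit of $x$ avoids $T_0$ during $[i,k)$. So $k-i$ is at most the first entry time of $c$ into $T_0$.
* If $i\le s_j(x)$, then $s_j(x)-i$ is the first entry time of $c$ into $T_j$. Indeed, an earlier entry at time $m$ would give $i+m\le k_{j-1}(x)$. This is impossible for $j=1$. For $j\ge2$ it contradicts (3), since $k_{j-1}(c)<m$.

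The number of times $i$ at which the pullback contains a critical point is therefore bounded independently of $x$ and $j$. This gives a degree bound $D$ for which every $k_j(x)<\ell(x)$ is good.

If $k_n(x)<\ell(x)$, then $x$ has $n$ good times. Otherwise apply (3) with $k=\ell(x)$. Every critical value of the pullback of $G$ to $x$ has the form $f^lc$, where either $c\in\mathcal C$ and $l\le k_n(c)$, or $c\in X$ and $l\le\ell(c)$. These points form a finite set independent of $x$. Choose $r<\varepsilon$ so that this set meets $B(A',r)$ only in $A'$. Then $x$ is $r$-regular. ∎

## 4. Covering the arcs

### 4.1 Distortion

Let $B\Subset B^+$ be Jordan domains in $V$ or $\iota V$, and let $b\subset B$ be a disc. Let $W\subset W^+$ be pullbacks of $B,B^+$ of depth $k$, with $W^+$ of degree at most $D$. Then
$$\operatorname{diam}W\le C\operatorname{dist}(W,\partial W^+),\qquad(\operatorname{diam}W)^2\le C\operatorname{area}(W\cap f^{-k}b).\tag{4}$$

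Indeed, $W$ has bounded hyperbolic diameter in $W^+$ [CJY, Lemma 2.2]. By the Schwarz lemma, $W\cap f^{-k}b$ contains a hyperbolic disc of definite radius. Koebe's theorem then gives (4). The constant depends only on $D$, on the hyperbolic diameter of $B$ and inradius of $b$ in $B^+$, and on the size of discs omitted by $V$ and $\iota V$.

When $B$ meets $\Omega$, we choose $b\Subset\Omega^\circ$ inside a single fundamental annulus of $f$. We call $W\cap f^{-k}b$ the *core* of $W$. Different pullbacks of $B$ have disjoint cores. Summing over all $W$ as above gives
$$\sum_W(\operatorname{diam}W)^2<\infty.\tag{5}$$
In particular, their diameters tend to $0$ with the depth.

**Lemma 4.1.** *For each $\lambda>0$, only finitely many lenses and classes have diameter greater than $\lambda$.*

*Proof.* By Lemma 2.1 it suffices to treat pullbacks of the nonprincipal lenses of the initial classes. A compact part of such a lens has a neighbourhood that pulls back univalently, so its pullbacks shrink by (5). It remains to treat lifts of tails ending in $A'$.

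Apply Proposition 3.2 with $\eta=\varepsilon/4$. Choose $n\ge1$ so that pullbacks of $B(a',\varepsilon/2)$ at good times $k\ge n$ have diameter less than $\varepsilon/4$. Take $r$ corresponding to $n+1$ good times. By (5), we can choose the tails so short that all lifts ending at $r$-regular points have diameter less than $\varepsilon/4$.

The same bound then holds for lifts ending at any $x\in X$, by induction on $\ell(x)$. If $x$ is not $r$-regular, it has a good time $k\ge n$. By induction, the $k$-th image of the lift lies in $B(a',\varepsilon/2)$, and the choice of $n$ applies.

This argument also shows that lifts ending at points with sufficiently many good times have diameter less than $\lambda$. All other endpoints are $r'$-regular for some fixed $r'$. For them, split the tail into a part in $B(A',r'/2)$ and a compact part in $\Omega$. The pullbacks of both parts shrink by (5). ∎

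### 4.2 Nests

A *condenser* is a pair $(E,U)$ with $E$ compact, $U$ open and $E\subset U$. It is *admissible* if no class meets both $E$ and the complement of $U$.

A *nest* around a class is a sequence of Jordan neighbourhoods $B^1\Subset\dots\Subset B^5$ such that each $(\overline{B^j},B^{j+1})$ is admissible. By Lemma 4.1, the union of the classes meeting a compact set is compact. Since classes are points or trees, each class has nests inside any of its neighbourhoods.

We now fix local data at each $a\in A$. If $a$ is repelling, let $O$ be a small punctured linearizing disc and put $\theta(z)=\log(1/|z-a|)$. If $a$ is parabolic with $\nu$ repelling petals, let $O$ be a union of $\nu$ small repelling petals and put $\theta(z)=|z-a|^{-\nu}$. Linearizing and Fatou coordinates [Mi1, §§8, 10] give the following facts.

* **(L1)** Near $a$, the Dirichlet integral of $\theta$ over $\{\theta\le S\}$ is $O(S^2)$.
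* **(L2)** On compact subsets of $O$ we have $g^{-m}\to a$ and $\theta\circ g^{-m}\asymp m$, and the gradients of $\theta\circ g^{-m}$ are uniformly bounded.
* **(L3)** There is a compact set $E_a\subset O$, disjoint from $\operatorname{int}\mathbf K$ and from the principal arcs, such that a punctured neighbourhood of $a$ is covered by $\operatorname{int}\mathbf K$, the principal lens, and the sets $g^{-m}E_a$, $m\ge0$.

For (L3) in the parabolic case, recall that the ends of each repelling cylinder lie in the parabolic basin.

Nonprincipal classes that come close to $a$ are small. Replacing $E_a$ by some $g^{-m}E_a$, we may therefore assume that every class meeting $E_a$ lies in $O$.

By compactness, we can choose $\lambda>0$ and finitely many *basic nests* around such classes, for all $a\in A$, with two properties:

* each $\overline{B^5}$ lies in the corresponding $O$ and avoids the principal arcs;
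* every class meeting some $E_a$ has its $\lambda$-neighbourhood in the set $B^1$ of a basic nest.

Choose $\eta$ so small that the following holds. If $z\in J$ and $0<\operatorname{dist}(z,A')<\eta$, then $f(z)\in g^{-m}E_a$, with $m$ so large that the local $f$-preimages of the sets $g^{-m}B^5$ lie in $B(A',\varepsilon)$. These local preimages are univalent. Fix the corresponding $D$ from Proposition 3.2.

A *pullback of a nest* consists of a component $W^2$ of $f^{-k}B^2$, the compact set $W^1=W^2\cap f^{-k}\overline{B^1}$, and the components $W^j\supset W^2$ of $f^{-k}B^j$ for $j=3,4,5$. Its degree is that of $W^5$.

A *piece* is a pullback of a basic nest of degree at most $D$. Let $\mathcal P_n$ be the family of pieces whose set $W^2$ is contained in the sets $W^2$ of at least $n$ pieces.

For a nontrivial class $Z$, let $Z^\tau$ be the union of $Z$ and the parts $|y|\le\tau$ of its lenses. Outside $\bigcup_Z Z^\tau$, the structure $\mu_t$ has dilatation at most $1/\tau$ and is independent of $t\ge1-\tau$. Call $Z$ *$r$-regular* if it is principal or all points of $Z\cap J$ are $r$-regular.

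**Lemma 4.2.**

1. *We have $\sum_{\mathcal P_n}(\operatorname{diam}W^2)^2\le C/n$.*
2. *For each $n$ there are $r,\tau>0$ such that every nontrivial class $Z$ is $r$-regular or satisfies $Z^\tau\subset W^1$ for some piece in $\mathcal P_n$.*
3. *Given $r$, take sufficiently small nests around the initial classes. Their pullbacks around the $r$-regular classes have degree at most $2^{d-1}$.*

*Proof.* (1) Let $\chi$ be the sum of the indicator functions of the sets $W^2$ of all pieces. By (5), $\int\chi\le C$. The cores of the pieces in $\mathcal P_n$ have bounded overlap. They lie in $\{\chi\ge n\}$, which has area at most $C/n$. Apply (4).

(2) Let $k$ be a good time for $x\in Z\cap J$. By the choice of $\eta$, it gives a piece of depth $k'=k+1+qm$ containing $Z$, such that the $\lambda$-neighbourhood of $f^{k'}Z$ lies in $B^1$. The orbit stays near $A$ from time $k+1$ to time $k'$. So different good times give different depths.

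Choose $n_0$ so that pieces of depth at least $n_0$ have $\operatorname{diam}W^2<\lambda$. Suppose $x$ has $n+n_0$ good times, and consider the deepest of the resulting pieces. At the depths of the first $n$ of them, the image of its $W^2$ has diameter less than $\lambda$, so it lies in the corresponding $B^1$. Hence the deepest piece belongs to $\mathcal P_n$.

By Lemma 4.1, there is $\tau$ such that $Y^\tau\subset B(Y,\lambda)$ for every nontrivial class $Y$. Since $f$ preserves $|y|$, we get $Z^\tau\subset W^1$. Now take $r$ from Proposition 3.2 for $n+n_0$ good times.

(3) Let $Z_0=f^kZ$ be initial. Choose a regular neighbourhood of $Z_0$ made of small discs about $Z_0\cap J$ and thin bands in $\Omega$ along the arcs. The bands contain no critical values. The pullback of each disc to a point of $Z\cap J$ is branched only at that point. So the pullback of the neighbourhood is a regular neighbourhood of $Z$. Its degree equals that of $Z\to Z_0$, and Lemma 2.1 applies. ∎

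The pullbacks in (3), including the initial nests themselves, are called *sleeves*. They satisfy (4) and (5). All but finitely many are small. Hence, by shrinking the initial nests, we can make all sleeves uniformly close to their classes.

## 5. Capacity estimates

Write $\mathcal E_t(u;S)$ for the Dirichlet integral of $u$ over $S$ in the structure $\mu_t$. Let $\operatorname{cap}_t(E,U)$ be the infimum of the total Dirichlet integral over functions equal to $1$ on $E$ and to $0$ outside $U$. Equivalently, it is the modulus of the family of curves joining $E$ to the complement of $U$.

Pulling back a condenser with degree at most $D$ multiplies its capacity by at most $D$.

**Lemma 5.1 (covering inequality).** *Let $u:\hat{\mathbb C}\to[0,1]$ be continuous with finite Dirichlet integral, equal to $1$ on $E$ and to $0$ outside $U$. Let $(E_i,U_i)$ be countably many condensers with $o_i=\operatorname{osc}(u,U_i)<1$. Then*
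$$\operatorname{cap}_t(E,U)^{1/2}\le\mathcal E_t\Big(u;\hat{\mathbb C}\setminus\bigcup E_i\Big)^{1/2}+5\Big(\sum_i o_i^2\operatorname{cap}_t(E_i,U_i)\Big)^{1/2}.$$

*Proof.* Straighten $\mu_t$. Let $\varrho_0=|\nabla u|$ outside $\bigcup E_i$ and $\varrho_0=0$ on this union. Let $\varrho_i$ be an almost extremal metric for $(E_i,U_i)$, vanishing outside $U_i$. Put
$$\varrho=\varrho_0+5\sup_i o_i\varrho_i .$$
The $L^2$-norm of $\varrho$ is at most the right-hand side, up to an arbitrarily small error. It suffices to show that almost every curve from $E$ to the complement of $U$ has $\varrho$-length at least $1$.

Along almost every such curve, $u$ is absolutely continuous. The values it takes outside $\bigcup E_i$ then form a set of measure at most the $\varrho_0$-length. The remaining values in $[0,1]$ are covered by the intervals $I_i=[\inf_{U_i}u,\sup_{U_i}u]$ for which the curve meets $E_i$.

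By Vitali's covering lemma, some disjoint subfamily of these intervals has total length at least one fifth of the measure of their union. The corresponding sets $U_i$ are disjoint. The curve leaves each of them, since $o_i<1$. So the second term of $\varrho$ contributes at least $5o_i$ in each. The total length is at least $1$. ∎

Define
$$M(t)=1+\max_{\text{basic nests}}\operatorname{cap}_t(\overline{B^1},B^2).$$
This is finite for each $t<1$.

**Lemma 5.2.** *Let $Z$ be a nontrivial class, $U$ an open neighbourhood of $Z$, and $\kappa>0$. There is a compact neighbourhood $E\subset U$ of $Z$ such that $\operatorname{cap}_t(E,U)\le\kappa M(t)$ for all $t$ near $1$.*

*Proof.* By pulling back, it suffices to treat initial classes. Take a smooth function $\theta_Z\ge1$ on $\hat{\mathbb C}\setminus(Z\cap J)$ that equals $\theta$ near the points of $Z\cap A$ and $\theta\circ f$ near the points of $Z\cap A'$.

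Put $H=\log(1/|y|)$ on the lenses of $Z$, and $H=0$ elsewhere. The function $\Theta=\theta_Z+H$ is locally Lipschitz off $Z$ and tends to infinity exactly at $Z$. Fix a large $R$ with $\{\Theta\ge R\}\subset U$. For large $L$, let
$$u=\min\big(1,\ L^{-1}\log^+(\Theta/R)\big),\qquad E=\{u=1\}.$$

We apply Lemma 5.1 to the condensers $g^{-m}(\overline{B^1},B^2)$, $m\ge m_0$, near the points of $Z\cap A$, and to their local $f$-preimages near the points of $Z\cap A'$. Here $m_0$ is fixed so that these condensers lie where $\theta_Z$ has its prescribed form. There are boundedly many for each $m$, and each has capacity at most $M(t)$.

The function $H$ is uniformly bounded on them, because $f$ preserves $|y|$ and the basic nests avoid the principal arcs. By (L2), $\Theta\asymp m$ on them, with bounded oscillation. So $u$ has oscillation at most $C/(mL)$ there. The sum in Lemma 5.1 is at most $CM(t)/L^2$.

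By (L3), if $R$ is large, the uncovered part of $\{0<u<1\}$ lies in $\operatorname{int}\mathbf K$ or in the lenses of $Z$. For $t$ near $1$ we have $\mu_t=\mu_1$ on this part.

On each half of a lens, $(\xi,H)$ are conformal coordinates for $\mu_1$, up to orientation. By (L2), $\Theta$ has bounded gradient in these coordinates, and $\Theta\asymp1+|\xi|+H$. Together with (L1), this bounds the Dirichlet integral of $\Theta$ over the uncovered part of $\{R<\Theta\le S\}$ by $CS^2$, for $S\le Re^L$.

Each shell $\{S\le\Theta\le2S\}$ thus contributes at most $C/L^2$ to the integral for $u$. There are $O(L)$ shells. Altogether $\operatorname{cap}_t(E,U)\le CM(t)/L$, with $C$ independent of $L$. ∎

**Proposition 5.3.** *As $t\to1$, the quantity $M(t)$ stays bounded. So does the capacity of every admissible condenser.*

*Proof.* Let $(E,U)$ be admissible. Choose a Lipschitz function $u:\hat{\mathbb C}\to[0,1]$ equal to $1$ exactly on $E$ and to $0$ exactly outside $U$. Its oscillation on each class is less than $1$. By Lemma 4.1, the supremum of these oscillations is also less than $1$.

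Fix a small $\kappa>0$ and make the following choices in order.

First use Lemma 4.2(1) to choose $n$ with
$$D\sum_{\mathcal P_n}\operatorname{osc}(u,W^2)^2\le\kappa .$$
The condensers $(W^1,W^2)$ of these pieces contribute at most $\kappa M(t)$ to the sum in Lemma 5.1.

Next take $r$ from Lemma 4.2(2), and choose sleeves so thin that $u$ has oscillation less than $1$ on each. By (5), the sum $S$ of the squares of the oscillations on their sets $W^2$ is finite.

Finally use Lemma 5.2 to choose, for each initial class, a compact neighbourhood $E_0$ inside its $B^2$ such that
$$2^{d-1}S\,\operatorname{cap}_t(E_0,B^2)\le\kappa M(t)$$
for $t$ near $1$. The pullbacks of $(E_0,B^2)$ to the sleeves also contribute at most $\kappa M(t)$.

For some $\tau>0$, the compact sets of these two families cover $\bigcup_Z Z^\tau$. Outside them, $\mu_t$ has dilatation at most $1/\tau$. Lemma 5.1 gives
$$\operatorname{cap}_t(E,U)\le C(E,U,\kappa)+100\,\kappa M(t)\tag{6}$$
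for $t$ near $1$.

Apply (6) to the finitely many condensers defining $M(t)$, with $\kappa=1/200$. We obtain $M(t)\le C+\frac12M(t)$. So $M(t)$ is bounded, and (6) gives the second assertion. ∎

**Proposition 5.4.** *For every class $Z$, every open neighbourhood $U$ of $Z$ and every $\kappa>0$, there is a compact neighbourhood $E\subset U$ of $Z$ with $\operatorname{cap}_t(E,U)\le\kappa$ for all $t$ near $1$.*

*Proof.* For nontrivial classes, combine Lemma 5.2 and Proposition 5.3. Let $Z=\{z\}$. If $z\notin J$, the dilatation of $\mu_t$ is uniformly bounded near $z$, and the assertion follows. Assume $z\in J$.

Suppose $z\in W^3$ for infinitely many pieces, or for infinitely many sleeves of one family. The corresponding sets $W^4$ shrink to $z$ by (5). The condensers $(\overline{W^3},W^4)$ have uniformly bounded capacity by Proposition 5.3. Choose $N$ of them inside $U$, each contained in the compact set of the previous one. Averaging their potentials gives capacity at most $C/N$, as required.

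Otherwise, by Lemma 4.2(1), we can choose $n$ so that no piece in $\mathcal P_n$ has $z\in W^3$. Take a corresponding family of sleeves and discard the finitely many with $z\in W^3$. The lenses of the discarded classes stay away from $z$. So, for some $\tau>0$, the remaining sets $W^1$ cover $\bigcup_Y Y^\tau$ near $z$. Their condensers $(W^1,W^2)$ have uniformly bounded capacity.

For a small $R>0$ and large $L$, put
$$u(w)=\min\big(1,\ L^{-1}\log^+(R/|w-z|)\big).$$
Since $z\notin W^3$, the first inequality in (4) shows that $|w-z|$ varies by a bounded factor on $W^2$. So $u$ has oscillation $O(1/L)$ there. The second inequality in (4) gives
$$\operatorname{osc}(u,W^2)^2\le\frac C{L^2}\int_{\text{core of }W^2}\frac{d\operatorname{area}(w)}{|w-z|^2}.$$

The cores have bounded overlap. Those for which the oscillation is nonzero lie in $\{Re^{-L}/C\le|w-z|\le CR\}$. Hence the sum in Lemma 5.1 is $O(1/L)$. The uncovered Dirichlet integral is at most $2\pi/(\tau L)$. Take $L$ large. ∎

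## 6. Convergence: proof of Theorem A

We use standard properties of moduli of annuli [LV].

**Compactness.** Each class has a Jordan neighbourhood $U$ omitting two of the three normalization points. Proposition 5.4 gives a closed Jordan neighbourhood $E$ of the class for which $h_t(U\setminus E)$ has arbitrarily large modulus when $t$ is near $1$. So $h_t(E)$ has arbitrarily small diameter.

By compactness of the sphere, every sequence $h_{t_j}$ with $t_j\to1$ is equicontinuous. Every limit $h$ is constant on classes.

**Fibres.** Suppose a fibre $\Phi$ of $h$ contains more than one class. Let $Z\subset\Phi$ be any class. Choose a Jordan neighbourhood $U$ of $Z$ that omits a point of $\Phi$ and two normalization points. Choose a closed Jordan neighbourhood $E$ of $Z$ with $(E,U)$ admissible.

Along the sequence defining $h$, the distance between the continua $h_t(E)$ and $h_t(\hat{\mathbb C}\setminus U)$ tends to $0$. The second has diameter bounded below. The annulus between them has modulus bounded below by Proposition 5.3. Teichmüller's estimate forces $\operatorname{diam}h_t(E)\to0$, so $E\subset\Phi$.

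Thus $\Phi$ is open and closed, which contradicts the normalization. The fibres of $h$ are therefore exactly the classes. As an injective local limit of conformal maps, $h$ is conformal on $\operatorname{int}\mathbf K$ and on $(\Omega^\circ,\mu_1)$.

**Uniqueness of the limit.** Let $h_s\to h$ along a sequence. Let $E$ be a closed Jordan disc in a Jordan domain $U$. We claim that
$$\limsup_{t\to1}\operatorname{cap}_t(h^{-1}E,h^{-1}U)\le\operatorname{cap}(E,U),\tag{7}$$
where the right-hand side uses the standard structure.

First, for any fixed nest in $V$ or $\iota V$, the inequalities (4) hold for the holomorphic maps $h_sfh_s^{-1}$ with constants independent of large $s$. There are three things to check:

* $h_s(B^2)$ has bounded hyperbolic diameter in $h_s(B^3)$, by Proposition 5.3;
* $h_s(b)$ contains a disc of definite size, because $h$ is injective on $\Omega^\circ$;
* $h_s(V)$ and $h_s(\iota V)$ omit discs of definite size, for the same reason.

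Consequently (5) and Lemma 4.2(1) hold for the sets $h_s(W^2)$, uniformly in large $s$.

Fix $\kappa>0$. Choose a smooth $v:\hat{\mathbb C}\to[0,1]$, equal to $1$ near $E$ and compactly supported in $U$, with Dirichlet integral at most $\operatorname{cap}(E,U)+\kappa$. For large $s$, the function $u=v\circ h_s$ is a test function for $(h^{-1}E,h^{-1}U)$.

Repeat the three choices in the proof of Proposition 5.3. By the uniform estimates just noted, they can be made independently of large $s$. The oscillation on thin sleeves is less than $1$ because $v\circ h$ is continuous and constant on classes. Since $M(t)$ is bounded, we can make the sum in Lemma 5.1 at most $\kappa$.

The resulting cover contains $\bigcup_Z Z^\tau$ for some $\tau>0$ independent of $s$. For $s,t\ge1-\tau$ we have $\mu_s=\mu_t$ outside the cover. The uncovered integral of $u$ is then at most the Dirichlet integral of $v$. Lemma 5.1 gives (7) as $\kappa\to0$.

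Let $h'$ be another limit. It has the same fibres as $h$, so $\varphi=h'\circ h^{-1}$ is a homeomorphism. The modulus of an annulus is continuous under Hausdorff convergence of its complementary continua. Hence (7) gives
$$\operatorname{cap}(\varphi E,\varphi U)\le\operatorname{cap}(E,U)$$
for all $E,U$ as above. Also $\varphi$ preserves orientation, being conformal on $h(\Omega^\circ)$. So $\varphi$ is $1$-quasiconformal, hence Möbius. It fixes three points, so $h'=h$.

**The limiting correspondence.** The maps $\iota_t=h_t\iota h_t^{-1}$ are Möbius involutions. The images of the three normalization points converge to distinct points. So $\iota_t$ converges to a Möbius involution $\iota_1$, and $\iota_1h=h\iota$.

The structure $\mu_t$ descends under $Q$. Straightening it in the target turns $Q\circ h_t^{-1}$ into a polynomial. If $z_0,\dots,z_d\in\mathbb C$ form one fibre of $Q$, this polynomial can be normalized as
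$$Q_t(z)=\prod_{j=0}^d\big(z-h_t(z_j)\big).$$
Since $h^{-1}(\infty)=\{\infty\}$, it converges to a monic polynomial $Q_1$ of degree $d+1$.

The corresponding product for any other finite fibre differs from $Q_t$ by a constant. Passing to the limit, $h$ maps fibres of $Q$ to fibres of $Q_1$, with multiplicities. Thus $F_1=\iota_1\circ\mathrm{Cov}_0^{Q_1}$ satisfies
$$F_1(h(z))=h(F(z))\qquad\text{for all }z.\tag{8}$$
This proves Theorem A. ∎

## 7. The limit is a mating

Put $\Lambda_-=h(K)$, $\Lambda_+=h(\iota K)$ and $\Omega_1=h(\Omega^\circ)$. By (8), $F_1$ is the correspondence obtained from $F$ by collapsing the arcs, and $\Omega_1$ is completely invariant. Its complement is $\Lambda_-\cup\Lambda_+$. The intersection $\Lambda_-\cap\Lambda_+$ consists of the $q$ collapsed principal arcs.

In the structure $\mu_1$, the end of $\Sigma\setminus\delta$ is a half-infinite cylinder. So $\Sigma\setminus\delta$ is a sphere with one puncture and cone points of orders $2$ and $d+1$. This orbifold is conformally $\mathbb H/\mathcal H_{d+1}$.

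The *principal components* of $\Omega^\circ$ are the $q$ components meeting $\partial V$, that is, those adjacent to the principal arcs. They are simply connected, because the principal arcs cut the annulus $\Omega$ into discs and all other arcs run to its boundary.

They contain no tips. Indeed, the free end of a slit either lies on an arc or is separated from $\partial V$ in $\Omega$ by an arc crossing that slit. This property passes to $f$-preimages and $\iota$-images.

Hence $\pi$ restricts on each principal component to the universal orbifold covering of $\Sigma\setminus\delta$. The fibres of $\pi$ are the grand orbits, so the stabilizer of the component is its deck group. After applying $h$, this stabilizer acts conformally as $\mathcal H_{d+1}$ on $\mathbb H$.

**Proof of Theorem B.** Start with a Bullett–Harvey mating of $z^2+c$. Since $c\notin\mathcal M_{1-p/q}$, the landing points are distinct, and Theorem A applies. As $\mathcal H_3=PSL_2(\mathbb Z)$, the preceding paragraphs show that $F_1$ is a mating with $r_{p/2q}$.

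Choose an affine coordinate $\zeta$ in which $Q_1$ is $\zeta^3-3k\zeta$, up to affine postcomposition. The involution $\iota_1$ does not fix $\infty$, so we may scale $\zeta$ to make its fixed points $1$ and $a$. The substitution $\zeta=(az+1)/(z+1)$ turns $\iota_1$ into $z\mapsto-z$ and gives (1).

For slope $0$, the principal arc passes through $c_*$ and through a fixed point of $\iota$. So a fixed point of $\iota_1$ is critical for $Q_1$. Scaling that point to $1$ gives $k=1$. It is nonzero because the two finite critical points of $Q$ lie in different classes, so those of $Q_1$ are distinct. ∎

**Proof of Theorem C.** Pinch an unpinched mating of $P$ with slope $0$. Every nonprincipal arc then ends at a tip and has just one endpoint in $J$. So $h$ is injective on each of $K$ and $\iota K$. Together with (8) and the conformality of $h$ on $\operatorname{int}\mathbf K$, this gives assertion 2.

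In this case $\Omega^\circ$ is a single principal component, so $\Omega_1\cong\mathbb H$, with deck group $\mathcal H_{d+1}$. On $\Omega_1$, the map $Q_1$ is proper of degree $d+1$, and its only critical point is the totally ramified point $\infty$. Its fibres are therefore the orbits of a rotation $\rho$ of order $d+1$. The branches of $F_1$ are $\iota_1\rho^j$, $1\le j\le d$.

The elements $\iota_1$ and $\rho$ generate the grand orbit relation, so they generate $\mathcal H_{d+1}=C_2*C_{d+1}$. A generating pair of orders $2$ and $d+1$ must fix adjacent vertices of the Bass–Serre tree; otherwise it would not act transitively on edges. Up to conjugacy and the choice of generator of $\langle\rho\rangle$, it is therefore the standard pair. This gives assertion 1. ∎
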